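# Intertwining operators on Arthur packets of p-adic groups, by vanishing cycles on Slodowy slices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Arthur's local intertwining relation for the principal series members of the ABV-packets of Arthur type of every split p-adic group. The group may be exceptional and the parameter may be ramified. We also prove that the normalized intertwining operators on these packets are holomorphic on the closed positive chamber, and invertible away from explicit hyperplanes. For all unipotent representations of split adjoint groups and their inner forms, we prove the relation up to a factor that does not depend on the Arthur parameter. The proofs are local and uniform. They realize an Arthur packet as the equivariant vanishing cycles of a Grothendieck–Springer sheaf on a Slodowy slice, and identify the normalizing L-factors with Euler classes of that slice.

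## 1. Introduction

### 1.1. Motivation

Arthur's local conjectures [A1] predict packets of representations, character identities for them, and the action of normalized intertwining operators on representations induced from them. The last prediction, [A1, Conjecture 7.1], is the *local intertwining relation*. It is what makes the spectral side of the trace formula computable in terms of packets.

Cunningham, Fiori, Moussaoui, Mracek and Xu [CFMMX] used vanishing cycles to define candidate packets for all p-adic groups. It was recently shown in [CHL], assuming a twisted Kazhdan–Lusztig hypothesis, that for classical groups these are Arthur's packets. That work also derives endoscopic character relations for these packets from desiderata for the Langlands correspondence.

The intertwining relation concerns operators, so it cannot be read off from Grothendieck groups. For quasisplit classical groups it is a theorem of Arthur and Mok, completed in [AGIKMS], and the proof uses the global trace formula. For exceptional groups we know of no general result when the parameter is non-trivial on both copies of $\mathrm{SL}_2$.

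### 1.2. Background

Let $F$ be a p-adic field with residue field of order $q$. Let $G$ be a split connected reductive group over $F$, with a pinning and the associated Whittaker datum. Let $P=MN$ be a standard parabolic subgroup, and write $I_P$ for normalized induction. Let
$$\psi:W_F\times \mathrm{SL}_2\times \mathrm{SL}_2\to \widehat M\subset\widehat G$$
be an Arthur parameter, the second $\mathrm{SL}_2$ being Arthur's. Write $\phi_\psi$ for its Langlands parameter and $\lambda$ for its infinitesimal parameter, and put $A_\psi=\pi_0Z_{\widehat G}(\psi)$.

In [CFMMX], an irreducible representation $\pi$ with infinitesimal parameter $\lambda$ determines a simple perverse sheaf $\mathcal P(\pi)$ on the Vogan variety. It then determines a representation $\mathsf{NEvs}_\psi\mathcal P(\pi)$ of $A_\psi$. The ABV-packet of $\psi$ consists of the $\pi$ for which this is non-zero.

We work with one *series* of representations at a time, in either of two settings.

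- **(PS)** $G$ is any split group, and the series consists of the constituents of principal series, with arbitrary ramification.
- **(U)** $G$ is split and adjoint, and the series consists of the unipotent representations of an inner form attached to one cuspidal datum (Section 3.1).

Summing over the series, put
$$\Sigma^G_\psi=\bigoplus_\pi \pi\otimes \mathsf{NEvs}_\psi\mathcal P(\pi),$$
and define $\Sigma^M_\psi$ in the same way.

Let $Z=Z(\widehat M)^\circ$ and $\mathfrak z=\operatorname{Lie}Z$. An element $\chi\in\mathfrak z$ gives unramified twists $\pi_\chi$ and $\psi_\chi$. We call $\chi$ *real* if it lies in $X_*(Z)\otimes\mathbb R$.

Let $u\in Z_{\widehat G}(\psi)$ normalize $\widehat M$, and let $w$ be the corresponding Weyl element. Put $\widehat{\mathfrak n}'=\mathrm{Ad}(u)^{-1}\widehat{\mathfrak n}$, and let $\rho$ be the representation of $\widehat M$ on $\widehat{\mathfrak n}/(\widehat{\mathfrak n}\cap\widehat{\mathfrak n}')$. Let
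$$\mathcal A(w,\pi_\chi):I_P(\pi_\chi)\to I_P((w\pi)_{w\chi})$$
be the standard intertwining operator, with the conventions of [AGIKMS]. Arthur's normalization of it is
$$R(w,\pi_\chi,\psi_\chi)=\epsilon(0,\rho)\frac{L(1,\rho)}{L(0,\rho)}\,\mathcal A(w,\pi_\chi),\tag{1}$$
where the local factors are those of $\rho\circ\phi_{\psi_\chi}$. The same formula with $\rho=\widehat{\mathfrak n}$ defines $R_{\bar P|P}$, up to a nowhere vanishing holomorphic factor.

The element $u$ acts on the Vogan variety of $M$. This gives an isomorphism $\theta_u:w\Sigma^M_\psi\to\Sigma^M_\psi$, defined in Section 6.2. It is determined up to one scalar, common to all $\psi$ with infinitesimal parameter $\lambda$. In setting (PS) the Whittaker datum fixes this scalar.

### 1.3. Main results

**Theorem A** (Local intertwining relation). *In setting (PS) there is an isomorphism*
$$I_P(\Sigma^M_\psi)\cong\Sigma^G_\psi$$
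*with the following property. For every $u\in Z_{\widehat G}(\psi)$ normalizing $\widehat M$, the operator $R(w,(\Sigma^M_\psi)_\chi,\psi_\chi)$ is holomorphic at $\chi=0$, and the isomorphism carries*
$$R(u,\psi):=I_P(\theta_u)\circ R(w,\Sigma^M_\psi,\psi)$$
*to the action of the image of $u$ in $A_\psi$.*

Taking traces gives, for every test function $\varphi$,
$$\operatorname{tr}\big(R(u,\psi)\,I_P(\Sigma^M_\psi,\varphi)\big)=\sum_\pi\operatorname{tr}\big(u,\mathsf{NEvs}_\psi\mathcal P(\pi)\big)\operatorname{tr}\pi(\varphi).$$
In particular, $u\mapsto R(u,\psi)$ is a homomorphism, and it is trivial on those $u$ lying in $Z_{\widehat G}(\psi)^\circ$.

Let $S_a$ be the irreducible representation of $\mathrm{SL}_2$ of dimension $a$. Decompose the $\psi(W_F)$-invariants in $\widehat{\mathfrak n}$ as $\bigoplus_iS_{a_i}\boxtimes S_{b_i}$, with $\mathfrak z$ acting on the $i$-th summand by a weight $\beta_i$.

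**Theorem B** (Holomorphy). *In setting (PS), let $\pi$ occur in $\Sigma^M_\psi$. Then $R_{\bar P|P}(\pi_\chi,\psi_\chi)$ is holomorphic at every real $\chi$ in the closed positive chamber. It is invertible there unless $\beta_i(\chi)=(a_i+b_i)/2$ for some $i$.*

Twisting $\psi$ by unitary characters gives holomorphy at every $\chi$ whose real part lies in that chamber.

**Theorem C.** *In setting (U) we again have $I_P(\Sigma^M_\psi)\cong\Sigma^G_\psi$. For each $u$ there is a non-zero meromorphic function $c_u$ on $\mathfrak z$, depending only on $\lambda$, $u$ and the series, with the following property. For every $\psi$ with infinitesimal parameter $\lambda$ that is centralized by $u$, the operator*
$$c_u(\chi)^{-1}I_P(\theta_u)\,R(w,(\Sigma^M_\psi)_\chi,\psi_\chi)$$
*is holomorphic at $0$, and its value there is the action of $u$.*

So within a series, the relation for one such $\psi$ with $\Sigma^M_\psi\neq0$, for instance a tempered one, implies it for all the others.

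### 1.4. Relation to other work

For classical groups the analogue of Theorem A is in [A2] and [AGIKMS], and the analogue of Theorem B is due to Mœglin [M]. We use none of their results on packets.

When Arthur's $\mathrm{SL}_2$ is trivial, the modules of Section 4 are Lusztig's standard modules [L2]. Theorem 5.1 is then a form of the induction theorem of [KL]. The description of $\mathsf{NEvs}$ by Slodowy slices was proposed in [CFMMX].

Lo and Ray [LR] relate parabolic induction to pullback on Vogan varieties. Droschl [D] uses vanishing cycles to study pole orders of intertwining operators in type A. Our main tools from sheaf theory are Braden's hyperbolic localization [B] and its compatibility with nearby cycles, due to Richarz [Ri].

### 1.5. Disclaimer

Theorems A and B concern the principal series members of a packet. For the other unipotent series we do not determine $c_u$. We do not prove twisted endoscopic identities for $\theta_u$, which is defined geometrically, in the same way as the packets. Unitarity is neither used nor proved.

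# Part 1. Intertwining operators and vanishing cycles

## 2. Overview

Section 3 states what we use from the theory of Hecke algebras. Section 4 realizes $\Sigma^G_\psi$ as the fibre at $0$ of a module $\mathcal M^G$ over $\mathbb C[\mathfrak z]$, on which $u$ acts.

Section 5 compares $\mathcal M^G$ with the modules induced from $\mathcal M^M$. The comparison for two parabolic subgroups produces an operator independent of $\psi$, multiplied by a quotient of Euler classes.

Section 6 shows that the first factor is the operator normalized by $\gamma$-factors, and that the second accounts for the rest of (1).

## 3. Hecke algebras and perverse sheaves

This section contains only known results.

### 3.1. The Grothendieck–Springer sheaf

Put $J=Z_{\widehat G}(\psi(W_F))$ and $J_M=Z_J(Z)$, with Lie algebras $\mathfrak j$ and $\mathfrak m$. A parabolic subgroup with Levi factor $M$ gives a parabolic subalgebra $\mathfrak p=\mathfrak m\oplus\mathfrak n$ of $\mathfrak j$, where $\mathfrak n=\mathfrak j\cap\widehat{\mathfrak n}$.

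The group $J\times\mathbb C^\times$ acts on $\mathfrak j$ by $(g,z)y=z^{-2}\mathrm{Ad}(g)y$. Write $H^\bullet_{\mathbb C^\times}(\mathrm{pt})=\mathbb C[r]$.

Let $(x,h_1,x^-)$ be the $\mathfrak{sl}_2$-triple of the first $\mathrm{SL}_2$ in $\psi$. Let $h_2$ and $\xi$ be the semisimple and lowering elements of the second. Put $h=h_1+h_2$. The Vogan variety and its group are
$$V=\{y\in\mathfrak j:[h,y]=2y\},\qquad H=Z_J(h).$$

In setting (PS) we may assume that $J_M$ contains a maximal torus $L$ of $\widehat G$, since otherwise the series is empty. In setting (U) the groups $J$ and $J_M$ are connected, and we fix a Levi subgroup $L\subset J_M$ with a cuspidal local system on a nilpotent orbit.

In both settings, let $K$ on $\mathfrak j$ and $K_M$ on $\mathfrak m$ be the generalized Grothendieck–Springer sheaves induced from this datum. Put $W=N_J(L)/L$ and $\mathfrak t=\operatorname{Lie}Z(L)$. The facts below are in [L2] and [S1], and hold for $M$ as well as for $G$.

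**(K1)** The algebra $\mathbb H=\mathrm{Ext}^\bullet_{J\times\mathbb C^\times}(K,K)$ is a graded Hecke algebra containing $\mathbb C[W]$. We always specialize to $r=\frac12$. The centre is then $\mathbb C[\mathfrak t]^W$.

**(K2)** Let $\kappa:\mathfrak p\to\mathfrak m$ be the projection, and put $\mathrm{Res}_{\mathfrak p}K=\kappa_!(K|_{\mathfrak p})$. This is a finite sum of copies of a shift of $K_M$. By Braden's adjunction [B], the $(\mathbb H,\mathbb H_M)$-bimodule
$$\mathbb B_{\mathfrak p}=\mathrm{Ext}^\bullet_{J_M\times\mathbb C^\times}(K_M,\mathrm{Res}_{\mathfrak p}K)$$
is $\mathbb H$ itself, with $\mathbb H_M$ acting through a parabolic embedding.

**(K3)** After equivariant localization at $(h/2,\frac12)$, the complex $K|_V$ becomes isomorphic to a semisimple $H$-equivariant complex $K_V=\bigoplus_{\mathcal P}\mathcal P\otimes U_{\mathcal P}$. Here $\mathcal P$ runs over simple equivariant perverse sheaves, and $U_{\mathcal P}$ is a graded vector space. The algebra $\mathbb H$ acts on $K_V$ by extension classes. Their components in the $\mathrm{Hom}(\mathcal P,\mathcal P)$ make the non-zero $U_{\mathcal P}$ into the simple $\mathbb H$-modules with the corresponding central character.

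In setting (PS), the idempotent $e_W$ of the trivial representation of $W$ cuts out the constant sheaf from $K$. Hence $e_WU_{\mathcal P}$ is a line when $\mathcal P=\mathbb C_V[\dim V]$, and is zero otherwise.

### 3.2. The local Langlands correspondence

The following is the Hecke algebra form of the correspondence. It combines Lusztig's reduction theorems [L1], [AMS] with [Ro], [S2] in setting (PS), and with [L3], [S3] in setting (U). See also [S1, Section 5].

**(D1)** Consider the finite length representations in the series whose infinitesimal parameters have elliptic part $\psi|_{W_F}$. There is an equivalence $\mathsf E$ from these to the finite-dimensional $\mathbb H$-modules with real central character. There is a similar equivalence $\mathsf E_M$ for $M$.

**(D2)** For irreducible $\pi$ we have $\mathsf E(\pi)\cong U_{\mathcal P(\pi)}$. In setting (PS), $\pi$ is generic if and only if $\mathcal P(\pi)$ is the constant sheaf.

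**(D3)** For each parabolic subgroup $P$ with Levi factor $M$, and for real $\chi$, there is a natural isomorphism
$$\mathsf E(I_P(\pi_\chi))\cong\mathbb B_{\mathfrak p}\otimes_{\mathbb H_M}\mathsf E_M(\pi)_\chi .$$
Near each real point, holomorphic families of homomorphisms on the two sides correspond.

The references treat standard parabolic subgroups, to which the others are conjugate. The choice between $\mathfrak p$ and its opposite in (D3) is forced by (D2). Indeed, for $\mathfrak j=\mathfrak{sl}_2$ and $V=\mathfrak n$, the module $H^\bullet_c(\mathfrak n,K_V)$ has the module of the skyscraper sheaf as its quotient, as the Langlands classification requires. From now on we often omit $\mathsf E$ and $\mathsf E_M$.

## 4. Arthur modules

The goal of this section is Proposition 4.1. Fix a non-degenerate invariant form on $\mathfrak j$, and put
$$S=x+\mathfrak j^{x^-},\qquad S_M=S\cap\mathfrak m,\qquad f(y)=(y\mid\xi),\qquad Y=\mathfrak j^{x^-}\cap\mathfrak j^{\xi}.$$
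Superscripts denote centralizers. Write $\Phi_f=\mathsf R\Phi_f[-1]$, which preserves perversity. Then
$$\mathsf{NEvs}_\psi\mathcal P=\Phi_f(\mathcal P|_{S\cap V})_x[-\dim Hx].\tag{2}$$
The right side is the normal Morse group at the covector $(x,\xi)$. Its agreement with the functor of [CFMMX] is proved in the appendix of [CHL].

With $d_z=\operatorname{diag}(z,z^{-1})$, put
$$D=\{(\psi(1,d_z,d_z),z):z\in\mathbb C^\times\},\qquad T=Z\times D.$$
The torus $T$ fixes $x$ and preserves $S$ and $f$, and $\mathfrak j^D=V$. Since $r=\frac12$, $T$-equivariant cohomology is a module over $\mathbb C[\mathfrak z]$. The point $\chi$ stands for $(\chi+h/2,\frac12)\in\operatorname{Lie}T$. The Euler class of a $T$-stable subspace $U\subset\mathfrak j$ is
$$e(U)=\det\big(\operatorname{ad}(\chi+h/2)-1\mid U\big).$$

For an equivariant complex $\mathcal F$ on $\mathfrak j$, put
$$\mu(\mathcal F)=H^\bullet_T\big(\{x\},\Phi_f(\mathcal F|_S)\big).$$
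Define $\mu_M$ on $\mathfrak m$ in the same way. The *Arthur modules* are
$$\mathcal M^G=\mu(K),\qquad\mathcal M^M=\mu_M(K_M).$$
The algebra $\mathbb H$ acts on $\mathcal M^G$. Each $u$ as in Section 1.2 normalizes $T$ and preserves $S$ and $f$. It therefore acts on $\mathcal M^G$, commuting with $\mathbb H$ and semilinearly over $\mathbb C[\mathfrak z]$.

**Proposition 4.1.** *The module $\mathcal M^G$ is free over $\mathbb C[\mathfrak z]$ near $0$. Its fibre at $0$ is $\Sigma^G_\psi$, compatibly with $u$. The module $\mathcal M^M$ is the family $(\Sigma^M_\psi)_\chi$.*

The proof will be given in Section 4.2.

### 4.1. Support

**Lemma 4.2.** *For $y\in S$, the map*
$$\mathfrak j^{x^-}\oplus[x^-,\mathfrak j]\to\mathfrak j,\qquad(v,a)\mapsto v+[a,y],$$
*is an isomorphism. For $y\in S_M$ the same holds with $\mathfrak n$ in place of $\mathfrak j$.*

*Proof.* For $y=x$ this is $\mathfrak{sl}_2$-theory. The operator $\operatorname{ad}x$ raises $h_1$-weights by $2$, while $\operatorname{ad}(y-x)$ does not raise them. So the map for $y$ differs from the map for $x$ by a unipotent factor. ∎

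**Lemma 4.3.** *The complex $\Phi_f(K|_S)$ is supported on $x+Y$. For an $H$-equivariant perverse sheaf $\mathcal P$ on $V$, the complex (2) is concentrated in degree $0$.*

*Proof.* By equivariance, the singular support of $K$ consists of commuting pairs $(y,\eta)$. By Lemma 4.2, $S$ is non-characteristic for $K$.

Suppose that $y$ lies in the support of $\Phi_f(K|_S)$. By [KS, 5.4.13 and 8.6.3], some $\eta\in\mathfrak j^y$ agrees with $\xi$ on $\mathfrak j^{x^-}$. Thus $\xi-\eta\in[x^-,\mathfrak j]$, and
$$[\xi,y]=[\xi-\eta,y]\in[[x^-,\mathfrak j],y].$$
On the other hand, $\xi$ commutes with $x$ and $x^-$, so $[\xi,y]=[\xi,y-x]\in\mathfrak j^{x^-}$. Lemma 4.2 now gives $[\xi,y]=0$.

The same argument on $V$ shows that $\Phi_f(\mathcal P|_{S\cap V})$ is supported on $x+(Y\cap V)$. The space $Y$ consists of lowest weight vectors for both copies of $\mathrm{SL}_2$, so $Y\cap V=0$. Finally, $\mathcal P|_{S\cap V}[-\dim Hx]$ is perverse by transversality. A perverse sheaf supported at a point lies in degree $0$. ∎

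### 4.2. Proof of Proposition 4.1

A stalk of vanishing cycles is the cohomology of a Milnor pair, which we may choose stable under the compact form of $T$. Apply the localization theorem to this pair and use (K3). Near $\chi=0$ we obtain
$$\mathcal M^G\cong\bigoplus_{\mathcal P}U_{\mathcal P}\otimes H^\bullet_T\big(\{x\},\Phi_f(\mathcal P|_{S\cap V})\big).$$
By Lemma 4.3 each summand is free, with fibre $U_{\mathcal P}\otimes\mathsf{NEvs}_\psi\mathcal P$ at $0$.

On this fibre $\mathbb H$ acts through $\mathrm{Ext}^\bullet(K_V,K_V)$. A class in $\mathrm{Ext}^k(\mathcal P,\mathcal P')$ with $k>0$ acts by zero, because the complexes (2) all lie in degree $0$. So the direct sum is one of $\mathbb H$-modules. It is compatible with $u$, because $u\in H$ and (K3) is $H$-equivariant. Now apply (D2).

The same argument applies to $M$. There $Z$ acts trivially on $\mathfrak m$, so by the Künneth formula $\mathcal M^M$ is the family of twists of its fibre at $0$. ∎

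## 5. Parabolic induction

Restriction to the zero section of $\kappa$ gives a morphism
$$a_{\mathfrak p}:\mathrm{Res}_{\mathfrak p}K\to K|_{\mathfrak m}.$$
Up to shift, its cone is a direct image from $\mathfrak m\times(\mathfrak n\smallsetminus0)$. The $J_M\times\mathbb C^\times$-equivariant Euler class $e(\mathfrak n)$ vanishes on that space. So $a_{\mathfrak p}$ becomes an isomorphism once $e(\mathfrak n)$ is inverted.

For two parabolic subalgebras with Levi factor $\mathfrak m$, put
$$\mathcal G_{\mathfrak p'|\mathfrak p}=\frac{e(\mathfrak n')}{e(\mathfrak n)}\,a_{\mathfrak p'}^{-1}a_{\mathfrak p}.$$
This is an isomorphism of bimodules $\mathbb B_{\mathfrak p}\to\mathbb B_{\mathfrak p'}$, after inverting central elements of $\mathbb H_M$. For each $\mathbb H_M$-module it gives a rational family of intertwining operators. *It does not depend on $x$ or $\xi$.*

**Theorem 5.1.** *There are homomorphisms of $\mathbb H\otimes\mathbb C[\mathfrak z]$-modules*
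$$\iota_{\mathfrak p}:\mathbb B_{\mathfrak p}\otimes_{\mathbb H_M}\mathcal M^M\to\mathcal M^G$$
*with the following properties.*

(a) *The map $\iota_{\mathfrak p}$ is an isomorphism wherever*
$$e(Y\cap\mathfrak n)=\prod_i\big(\beta_i(\chi)-(a_i+b_i)/2\big)$$
*is non-zero. In particular it is an isomorphism near $\chi=0$.*

(b) *As rational functions of $\chi$,*
$$\iota_{\mathfrak p'}^{-1}\iota_{\mathfrak p}=\frac{e(\mathfrak n^{x^-})}{e(\mathfrak n'^{\,x^-})}\,\mathcal G_{\mathfrak p'|\mathfrak p}.$$

(c) *If $\mathfrak p'=\mathrm{Ad}(u)^{-1}\mathfrak p$, then $u\circ\iota_{\mathfrak p'}=\iota_{\mathfrak p}\circ u$.*

*Proof.* By (K2), the source of $\iota_{\mathfrak p}$ is $\mu_M(\mathrm{Res}_{\mathfrak p}K)$. We construct the map in three steps.

*Step 1: passing to the slice.* Put $S_P=S\cap\mathfrak p$. For a complex $\mathcal F$ on $S$, put $\mathrm{Res}_S\mathcal F=\kappa_!(\mathcal F|_{S_P})$. Let $a_S:\mathrm{Res}_S\mathcal F\to\mathcal F|_{S_M}$ be restriction to the zero section. Consider
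$$[x^-,\mathfrak n]\times S_P\to S_M+\mathfrak n,\qquad(a,y)\mapsto\mathrm{Ad}(e^a)y.$$
This is a $T$-equivariant map of vector bundles over $S_M$, polynomial on the fibres. Here $T$ acts on $a$ by the adjoint action. By Lemma 4.2, its linear part along the fibres is invertible. A cocharacter of $Z$ acts on all the fibres with positive weights, so the map is an isomorphism.

Since $K$ is $J$-equivariant, its pullback is $\mathbb C\boxtimes K|_{S_P}$. Integration over $[x^-,\mathfrak n]$ therefore gives a Thom isomorphism
$$(\mathrm{Res}_{\mathfrak p}K)|_{S_M}\cong\mathrm{Res}_S(K|_S)[-2\dim[x^-,\mathfrak n]].$$
Under it, $a_{\mathfrak p}$ becomes $a_S$ multiplied by the Euler class of $[x^-,\mathfrak n]$ for the adjoint action. The map $\operatorname{ad}x$ identifies this representation with the subspace $[x,\mathfrak n]\subset\mathfrak j$, which is a complement to $\mathfrak n^{x^-}$. So this Euler class is
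$$e(\mathfrak n)/e(\mathfrak n^{x^-}).\tag{3}$$

*Step 2: vanishing cycles.* The functor $\mathrm{Res}_S$ is hyperbolic localization for a cocharacter of $Z$, and $f$ is $Z$-invariant. The base change morphism
$$\mathrm{Res}_S\,\Phi_f(K|_S)\to\Phi_f\,\mathrm{Res}_S(K|_S)\tag{4}$$
is therefore an isomorphism. This is [Ri, Theorem 3.3] for nearby cycles, and follows for vanishing cycles by taking cones. By naturality of base change, (4) and the maps $a_S$ form a commutative square with
$$\Phi_f(K|_S)|_{S_M}\to\Phi_f(K|_{S_M}).$$
Write $\mathrm{res}:\mathcal M^G\to\mu_M(K|_{\mathfrak m})$ for the map induced by this last morphism. It does not depend on $\mathfrak p$.

*Step 3: restriction to $x$.* By Lemma 4.3, the stalk at $x$ of the left side of (4) is
$$R\Gamma_c\big(x+(Y\cap\mathfrak n),\Phi_f(K|_S)\big).$$
Restriction to $x$ maps its equivariant cohomology to $\mathcal M^G$. Define $\iota_{\mathfrak p}$ as the composite of Step 1, the inverse of (4), and this restriction.

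The cone of the restriction is computed on $(Y\cap\mathfrak n)\smallsetminus0$, so it is killed by $e(Y\cap\mathfrak n)$. The space $Y\cap\mathfrak n$ has one vector in each summand $S_{a_i}\boxtimes S_{b_i}$, of $h$-weight $2-a_i-b_i$. This proves (a).

Steps 1 and 2, together with (3), give
$$\mathrm{res}\circ\iota_{\mathfrak p}=\frac{e(\mathfrak n^{x^-})}{e(\mathfrak n)}\,\mu_M(a_{\mathfrak p}).$$
Both $\iota_{\mathfrak p}$ and $\mu_M(a_{\mathfrak p})$ are invertible for generic $\chi$. Comparing this identity for $\mathfrak p$ and $\mathfrak p'$ gives (b).

Each step is functorial in $K$ and involves no choices. Hence $\iota_{\mathfrak p}$ is $\mathbb H$-linear, and (c) holds by transport of structure. ∎

## 6. Normalized intertwining operators

### 6.1. L-factors as Euler classes

We may rewrite (1) as
$$R=\frac{L(1,\rho)}{L(1,\rho^\vee)}\,\mathcal A^\gamma,\qquad\text{where }\ \mathcal A^\gamma=\gamma(0,\rho)\,\mathcal A.\tag{5}$$
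The $\gamma$-factor of a Langlands parameter depends only on its infinitesimal parameter. So $\mathcal A^\gamma$ depends on $\lambda$, but not otherwise on $\psi$.

**Lemma 6.1.** *We have*
$$\frac{L(1,\rho)}{L(1,\rho^\vee)}=\omega(\chi)\,\frac{e(\mathfrak n^{x^-})}{e(\mathfrak n'^{\,x^-})},$$
*where $\omega$ is holomorphic and non-zero at every real $\chi$. If $\widehat{\mathfrak n}'=\mathrm{Ad}(u)^{-1}\widehat{\mathfrak n}$ with $u$ centralizing $\psi$, then $\omega(0)=1$.*

*Proof.* Let $\mathfrak u\subset\widehat{\mathfrak g}$ be stable under $\widehat M$, and let $\mathrm{Fr}$ be an arithmetic Frobenius. Identifying $\mathfrak u/[x,\mathfrak u]$ with $\mathfrak u^{x^-}$ gives
$$L(1,\mathfrak u^\vee\circ\phi_{\psi_\chi})^{-1}=\det\big(1-\psi(\mathrm{Fr})\,q^{\operatorname{ad}(\chi+h/2)-1}\mid\mathfrak u^{I_F,\,x^-}\big).$$
Let $\ell(\mathfrak u)$ be this function divided by $e((\mathfrak u\cap\mathfrak j)^{x^-})$. It is a product of factors $(1-q^m)/m$ and $1-\zeta q^m$. Here $|\zeta|=1$ and $\zeta\neq1$, and $m$ is real when $\chi$ is real. So $\ell(\mathfrak u)$ is holomorphic and non-zero at real points.

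Since $\rho^\vee\cong\widehat{\mathfrak n}'/(\widehat{\mathfrak n}\cap\widehat{\mathfrak n}')$, we have $\omega=\ell(\widehat{\mathfrak n})/\ell(\widehat{\mathfrak n}')$. The value of $\ell(\mathfrak u)$ at $0$ depends only on $\mathfrak u$ as a representation via $\psi$. The element $u$ identifies $\widehat{\mathfrak n}'$ with $\widehat{\mathfrak n}$ as such representations, so $\omega(0)=1$. ∎

### 6.2. Comparison of the two operators

Let $\mathcal C_\lambda$ be the category of finite length representations of $M$ in the series with infinitesimal parameter $\lambda$.

The element $u$ preserves the $J_M$-conjugacy class of the cuspidal datum. This is clear in setting (PS). In setting (U) it holds because a cuspidal Levi type corresponds to a unique set of simple roots, and its normalizer fixes the cuspidal local system [L2].

Choose an isomorphism $u_*K_M\cong K_M$. It gives an autoequivalence $u_*$ of $\mathbb H_M$-modules. For $\mathfrak p'=\mathrm{Ad}(u)^{-1}\mathfrak p$, it also gives natural isomorphisms
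$$u_{\mathbb B}:\mathbb B_{\mathfrak p'}\otimes X_\chi\to\mathbb B_{\mathfrak p}\otimes(u_*X)_{w\chi},\qquad u_{\mathcal M}:u_*\mathcal M^M\to\mathcal M^M.$$
The action of $u$ in Theorem 5.1(c) on the source of $\iota_{\mathfrak p'}$ is $(1\otimes u_{\mathcal M})\circ u_{\mathbb B}$.

**Lemma 6.2.** *There is a natural isomorphism $\eta:\mathsf E_M(w\pi)\to u_*\mathsf E_M(\pi)$ on $\mathcal C_\lambda$. On irreducible objects it is unique up to one common scalar. There is a non-zero meromorphic function $c$ such that*
$$(1\otimes\eta)\circ\mathcal A^\gamma(w,\pi_\chi)=c(\chi)\,u_{\mathbb B}\circ\mathcal G_{\mathfrak p'|\mathfrak p}$$
*for all irreducible $\pi\in\mathcal C_\lambda$. Similarly, $\mathcal A^\gamma_{\bar P|P}=c'(\chi)\,\mathcal G_{\bar{\mathfrak p}|\mathfrak p}$ with $c'$ independent of $\pi$.*

*Proof.* Let $\chi$ be real and generic. Then $\mathcal A^\gamma(w,\pi_\chi)$ and $u_{\mathbb B}\mathcal G_{\mathfrak p'|\mathfrak p}$ are natural isomorphisms on $\mathcal C_\lambda$, with the same source.

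The functor $\pi\mapsto I_P(\pi_{w\chi})$ is fully faithful on $\mathcal C_\lambda$. This follows from Frobenius reciprocity and the geometric lemma, because the other terms of the Jacquet module have different cuspidal supports. So the two operators differ by $1\otimes\eta_\chi$, for a natural isomorphism
$$\eta_\chi:\mathsf E_M(w\pi)\to u_*\mathsf E_M(\pi).$$
This proves that $\eta$ exists.

By (D1), $\mathcal C_\lambda$ is the category of finite-dimensional modules over the completion of $\mathbb H_M$ at one central character. By (K1), the centre of this completion is a local ring. Hence a natural automorphism of the identity functor acts on all irreducible objects by the same scalar.

This gives the uniqueness of $\eta$. Applied to $\eta\,\eta_\chi^{-1}$, it gives the scalar $c(\chi)$. That scalar is meromorphic in $\chi$ because both operators are. The argument for $\bar P|P$ is the same. ∎

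Define $\theta_u$ by
$$\mathsf E_M(\theta_u)=u_{\mathcal M}\circ\eta .$$

In setting (PS) we normalize $\eta$ as follows. The tempered parameter $\psi_0(v,g,g')=\psi(v,g,g)$ has infinitesimal parameter $\lambda$ and is centralized by $u$. For $\psi_0$, the slice $S\cap V$ is a point, so (2) is a stalk. By (D2), the generic irreducible representation $\pi_0\in\mathcal C_\lambda$ therefore occurs exactly once in $\Sigma^M_{\psi_0}$. We scale $\eta$ so that $\theta_u:w\pi_0\to\pi_0$ preserves the Whittaker functional.

### 6.3. Proof of Theorem C

By Proposition 4.1, Theorem 5.1(a) and (D3), the fibre of $\iota_{\mathfrak p}$ at $0$ is an isomorphism $I_P(\Sigma^M_\psi)\to\Sigma^G_\psi$. Combining (5) with Lemmas 6.1 and 6.2, and then with Theorem 5.1(b) and (c), gives
$$\begin{aligned}
I_P(\theta_u)\,R(w,(\Sigma^M_\psi)_\chi,\psi_\chi)
&=c(\chi)\,\omega(\chi)\,\frac{e(\mathfrak n^{x^-})}{e(\mathfrak n'^{\,x^-})}\,(1\otimes u_{\mathcal M})\,u_{\mathbb B}\,\mathcal G_{\mathfrak p'|\mathfrak p}\\
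&=c(\chi)\,\omega(\chi)\;\iota_{\mathfrak p}^{-1}\,u\,\iota_{\mathfrak p}.
\end{aligned}\tag{6}$$
The operator $\iota_{\mathfrak p}^{-1}u\,\iota_{\mathfrak p}$ is holomorphic at $0$, and by Proposition 4.1 its value there is the action of $u$ on $\Sigma^G_\psi$. Also $\omega(0)=1$, and $c$ does not depend on $\psi$. Take $c_u=c$. ∎

This argument applies in both settings.

### 6.4. Proof of Theorem A

By (6), it remains to show that $c$ is holomorphic at $0$ with $c(0)=1$. Since $c$ does not depend on $\psi$, we may compute it using $\psi_0$ and the summand $\pi_0$.

We use Shahidi's theorem [Sh, Theorem 3.5]; see also [AGIKMS]. It states that the Jacquet integral $\Omega_\chi$ on $I_P((\pi_0)_\chi)$ is holomorphic and nowhere zero, and that $\mathcal A^\gamma$ preserves Jacquet integrals. For principal series the Langlands–Shahidi factors are products of Tate factors, so they agree with the Artin factors in (5).

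For $\psi_0$ the factors $L(1,\rho)$ and $L(1,\rho^\vee)$ are regular at $\chi=0$, by temperedness. So the Euler classes in Lemma 6.1 are non-zero at $0$, and they are equal there because $u$ identifies $\mathfrak n'$ with $\mathfrak n$. Hence $L(1,\rho)/L(1,\rho^\vee)$ takes the value $1$ at $0$.

Compose (6) with the Jacquet integral. By the normalization of $\theta_u$, the left side tends to $\Omega_0$ as $\chi\to0$.

On the right side, $\Omega_0$ factors through the generic constituent of $\Sigma^G_{\psi_0}$. Its multiplicity space is a stalk of the constant sheaf, on which $u$ acts trivially. So the right side is $c(\chi)$ times a holomorphic family with value $\Omega_0$ at $0$. Therefore $c$ is holomorphic at $0$ and $c(0)=1$. ∎

### 6.5. Proof of Theorem B

Fix a real $\chi_0$ in the closed positive chamber. By (5), Lemmas 6.1 and 6.2, and Theorem 5.1(b),
$$R_{\bar P|P}\big((\Sigma^M_\psi)_\chi,\psi_\chi\big)=c'(\chi)\,\omega(\chi)\,\iota_{\bar{\mathfrak p}}^{-1}\iota_{\mathfrak p}.$$
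The weights of $\bar{\mathfrak n}$ are non-positive at $\chi_0$. So $\iota_{\bar{\mathfrak p}}$ is invertible at $\chi_0$ by Theorem 5.1(a). The map $\iota_{\mathfrak p}$ is holomorphic, and it is invertible off the stated hyperplanes. It remains to show that $c'$ is holomorphic and non-zero at $\chi_0$.

If it is not, then $c'$ has non-zero order along some holomorphic arc through $\chi_0$. We may take the arc, with parameter $t$, to be generic away from $t=0$.

Let $\mathcal R:I_P((\pi_0)_\chi)\to I_{\bar P}((\pi_0)_\chi)$ be a meromorphic family of isomorphisms along the arc. Choose $k$ such that $t^k\mathcal R$ is holomorphic. Let $v(\mathcal R)$ be the number of generic composition factors of the cokernel of $t^k\mathcal R$, minus $k$.

By (D2) and Section 3.1, both the Whittaker functor and $e_W\mathsf E$ are exact functors that count generic composition factors. Each has rank one on the two induced families. So $v(\mathcal R)$ is the order in $t$ of the map that $\mathcal R$ induces under either functor.

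The Whittaker functor gives $v(\mathcal A^\gamma_{\bar P|P})=0$, by Shahidi's theorem.

For the other functor, $e_WK$ is the constant sheaf, on which $a_{\mathfrak p}$ is the Thom isomorphism multiplied by $e(\mathfrak n)$. So $\mathcal G_{\bar{\mathfrak p}|\mathfrak p}$ induces an isomorphism on the $e_W$-part, and $v(\mathcal G_{\bar{\mathfrak p}|\mathfrak p})=0$.

By Lemma 6.2, the order of $c'$ along the arc is the difference of these two numbers, which is zero. This is a contradiction. ∎

# Part 2. Examples

## 7. SO(5), Siegel parabolic

Let $G=\mathrm{SO}(5)$ and $M=\mathrm{GL}(2)$, and let $\psi$ be the parameter of the trivial representation of $M$. This is the parameter $\psi_0$ of the singular $\mathrm{SO}(5)$ example in [CFMMX]. Here $Z_{\widehat G}(\psi)=\mathrm O(2)$.

The tables of [CFMMX] give
$$\Sigma^G_\psi=\pi(\phi_0)\oplus\pi(\phi_2,+),$$
with $A_\psi$ acting by the characters $+$ and $-$ respectively. Take $u\notin\mathrm{SO}(2)$. By Theorem A, $R(u,\psi)$ is $+1$ on the spherical summand $\pi(\phi_0)$ and $-1$ on the coronal summand $\pi(\phi_2,+)$.

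The Euler classes matter here. For the twist by $|\det|^s$ we have $\mathfrak n=S_1\boxtimes S_3$, of weight $2s$, and
$$\frac{e(\mathfrak n^{x^-})}{e(\bar{\mathfrak n}^{x^-})}=\frac{2s\,(2s-1)(2s-2)}{(-2s)(-2s-1)(-2s-2)}\longrightarrow-1\quad\text{as }s\to0.$$
So normalizing by $\gamma$-factors alone would give the opposite signs.

By Theorem B, the operator is invertible for all $s\ge0$ with $s\ne1$. At $s=1$ the induced representation has the trivial representation as its quotient.

## 8. F₄, a parameter non-trivial on both copies of SL(2)

Let $\widehat G=F_4$, and let $\widehat M$ be the Levi subgroup of type $C_3$. Let $\psi$ be trivial on $W_F$ and given by $S_2\boxtimes S_3$ in $\mathrm{Sp}_6$.

Arthur's $\mathrm{SL}_2$ has centralizer $G_2$, in which the other $\mathrm{SL}_2$ is a root subgroup. So $Z_{\widehat G}(\psi)=\mathrm{SL}_2$ is connected. Theorem A shows that $R(u,\psi)$ is the identity.

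The nilradical is the sum of the 14-dimensional third fundamental representation of $\mathrm{Sp}_6$ and a line. Let $\chi$ have weights $s$ and $2s$ on these. Restricting along $\psi$ gives
$$\widehat{\mathfrak n}=\big(S_4\boxtimes S_1\ \oplus\ S_2\boxtimes S_5\big)\ \oplus\ S_1\boxtimes S_1 .$$
By Theorem B, on each principal series member of the packet of $M$, the normalized operator is holomorphic for $s\ge0$. It is invertible there except possibly at $s=\frac12,\frac52,\frac72$.
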